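\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amsthm, amsfonts, amssymb, latexsym}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\bC}{\mathbf C}

\title[Products with a single translate]{A near-optimal cardinality estimate for products with a single translate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite set $A$ of at least three complex numbers contains an element $a$ such that
$$|(a+A)B| \geq \frac{|A||B|}{(\log |A||B|)^{O(\log\log |A|)}}$$
for all finite sets $B$ of non-zero complex numbers. Consequently, the $k$-fold product set of $a+A$ has size $|A|^{k-o(1)}$ for every fixed $k$. Roche-Newton obtained the optimal exponent for a product of two translates, both of which had to be chosen. Here one choice suffices, and the number of factors is arbitrary. This proves a conjecture of Fang, He and Zhu, and also gives $|A(A+A)|\geq |A|^{2-o(1)}$. The proof uses the product formula for number fields in place of incidence geometry.
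\end{abstract}

\maketitle

\section{Introduction}
A guiding principle of sum-product theory is that a typical additive shift destroys multiplicative structure. To measure this, write
$$AB:=\{ab:a\in A,\ b\in B\},$$
and let $A^{(k)}$ denote the $k$-fold product set $A\cdots A$. Strengthening a bound of Roche-Newton and Rudnev \cite{RNR}, Roche-Newton \cite{RN} showed that any finite $A\subset\mathbb C$ has elements $a,a'$ for which\footnote{We write $X\ll Y$, $Y\gg X$ or $X=O(Y)$ if $|X|$ is at most an absolute constant times $Y$, and $X\approx Y$ if $X\ll Y\ll X$. The symbol $\E$ denotes an average or expectation, and $u^+=\max(u,0)$.}
\begin{equation}\label{old}
|(A-a)(A-a')|\gg\frac{|A|^2}{\log|A|}.
\end{equation}

His proof uses the Szemer\'edi-Trotter Theorem to bound a multiplicative energy, averaged over all pairs $(a,a')$. It needs exactly two factors, each with its own free shift. Outside this situation, the known bounds fall short by a power of $|A|$. For equal shifts, Fang, He and Zhu \cite{FHZ} recently proved that
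$$\max_{a\in A}|(A+a)(A+a)|\gg|A|^{5/3}.$$
They conjectured \cite[Conjecture 1]{FHZ} that the correct exponent is $2-o(1)$, even if $a$ must be taken from a prescribed set $D$ with $|D|\approx|A|$. With one factor unshifted, even the larger set $A(A+A)$ was only known to have size at least $|A|^{3/2+1/42-o(1)}$, a result of Bloom \cite{Bloom}; see the discussion in \cite{RSW}. For three factors, the best bound that we know of is
$$|(A-A)^{(3)}|\geq|A|^{17/8-o(1)},$$
due to Balog, Roche-Newton and Zhelezov \cite{BRZ}. These three results are for real sets.

Near-maximal growth cannot be taken for granted in such problems. The sum-product conjecture is false over $\mathbb R$ \cite{BSSZ}, and the sets $AA+A$, $A(A+1)$ and $(A+1)(A+1)$ can all have size $O(|A|^{2-c})$ for some $c>0$ \cite{RSW}.

Our main result says that, with few exceptions, a translate of $A$ expands every set almost as much as possible.

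\begin{theorem}\label{main}
There is an absolute constant $\kappa$ with the following property. For any finite $A\subset\mathbb C$ with $|A|\geq3$, there is a set $E\subset\mathbb C$ with $|E|<|A|/2$ such that
$$|(A-a)B|\geq\frac{|A||B|}{(\log(|A||B|))^{\kappa\log\log|A|}}$$
for all $a\in\mathbb C\setminus E$ and all finite non-empty $B\subset\mathbb C\setminus\{0\}$.
\end{theorem}

Since $B$ may depend on $a$, the theorem can be iterated.

\begin{cor}\label{maincor}
Let $A,D\subset\mathbb C$ be finite, with $|A|\geq3$ and $|D|\geq|A|/2$. Then some $a\in D$ satisfies
\begin{align*}
|(A+a)(A+a')|&\geq|A|^2e^{-O((\log\log|A|)^2)}&&\text{for every }a'\in\mathbb C,\\
|(A+a)^{(k)}|&\geq|A|^ke^{-O_k((\log\log|A|)^2)}&&\text{for every }k\geq2.
\end{align*}
In particular, $|A(A\pm A)|\geq|A|^{2-o(1)}$ and $|(A\pm A)^{(k)}|\geq|A|^{k-o(1)}$.
\end{cor}

Thus the exponents $5/3$, $3/2+1/42$ and $17/8$ become $2$, $2$ and $3$, all of which are best possible. The error term is weaker than that of \eqref{old}, and we do not improve the logarithm in the case of two freely chosen shifts.

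The method owes its starting point to OpenAI's proof of the weak pinned distance conjecture \cite{OAI}. That paper moves a configuration into a number field, groups its points into cells at every place, and deduces from the product formula that the total overlap of two distinct points is a sum of functions of the individual points. Lemmas \ref{identity} and \ref{variance} are versions of this identity and of the variance estimate derived from it there. Treating small cells as smaller instances of the problem, complementing giant cells, and separating off the case of bounded height are also ideas from \cite{OAI}. The theorem in \cite{OAI} concerns Euclidean distances and gives no rate. The additional work here is to handle an arbitrary set $B$, and to arrange an induction with only $O(\log\log|A|)$ stages.

We use the following standard facts \cite[Chapter 1]{BG}. For a place $v$ of a number field $F$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value, and put $\nu_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Let $\iota_v$ be $1$ if $v$ is infinite and $0$ otherwise, so that $\sum_v\nu_v\iota_v=1$. For $x\in F^*$, the product formula states that $\sum_v\nu_v\log|x|_v=0$. The height
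$$h(x)=\sum_v\nu_v(\log|x|_v)^+=\frac12\sum_v\nu_v\big|\log|x|_v\big|$$
does not depend on $F$. With $h(0)=0$, it satisfies
$$h(1/x)=h(x),\qquad h(xy)\leq h(x)+h(y),\qquad h(x\pm y)\leq h(x)+h(y)+1.$$
In particular, $h(x/y)$ is a pseudometric on $\Qb^*$. We also need one consequence of Bilu's equidistribution theorem \cite{Bilu}.

\begin{theorem}[Bilu]\label{bilu}
Let $\lambda_1,\lambda_2,\dots$ be distinct non-zero algebraic numbers with $h(\lambda_i)\to0$. For each integer $k\geq1$, the mean of $(z/|z|)^k$ over the conjugates $z$ of $\lambda_i$ tends to zero.
\end{theorem}

\section{Overlap bound}\label{overlap}
Fix a number field $F$, and for each infinite place fix a corresponding embedding in $\mathbb C$. A \emph{ball} $C$ has a place $v=v(C)$ and a level $t=t(C)\in\mathbb R$. If $v$ is finite, $C$ is a class of the equivalence relation $|x-y|_v\leq e^t$ on $F$. If $v$ is infinite, $C$ is a closed disc of radius $e^t$ in $\mathbb C$. For fixed $v$ and $t$, we give the balls counting measure in the first case, and Lebesgue measure on the centre divided by $\pi e^{2t}$ in the second. Integrating against $\nu_v\,dt$ and summing over $v$ defines a measure $w$ on all balls. Integrals, inner products and $L^2$ norms refer to $w$. Write $1_z(C)=1$ if $z\in C$, and $1_z(C)=0$ otherwise.

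For fixed $v$ and $t$, the balls containing a given point have mass $1$. Those containing two distinct points $a,b$ have mass
\begin{equation}\label{pair}
\PP(\log|a-b|_v+\zeta_v\leq t),
\end{equation}
where the random variable $\zeta_v$ is as follows. At a finite place, $\zeta_v=0$. At an infinite place, $\PP(\zeta_v\leq u)$ is the proportion of a unit disc covered by its translate through a distance $e^{-u}$, which is at least $1-e^{-u}$. In both cases
$$\zeta_v\geq-\iota_v,\qquad\E\zeta_v^+\leq\iota_v,\qquad\PP(0\leq\zeta_v\leq\iota_v)\gg1.$$
Hence, for $a\neq c$ and any real numbers $u_v$,
\begin{equation}\label{basic}
w\{C:a\in C,\ c\notin C,\ t(C)\geq u_{v(C)}\}\leq\sum_v\nu_v(\log|a-c|_v-u_v)^++1.
\end{equation}

Let $W(a,b;c)=\int1_a1_b(1-1_c)$. For distinct $a,b,c$ we have
\begin{equation}\label{triple}
h\Big(\frac{c-a}{b-a}\Big)\leq W(a,b;c)\leq h\Big(\frac{c-a}{b-a}\Big)+2.
\end{equation}
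The upper bound follows from \eqref{basic} with $u_v=\log|a-b|_v-\iota_v$. For the lower bound, integrate the positive part of the difference between the masses \eqref{pair} for $(a,b)$ and $(a,c)$. In particular, the balls containing at least two, but not all, points of a given finite set have finite measure. By \eqref{pair} and the product formula,
\begin{equation}\label{product}
\int(1_a1_b-1_{a'}1_{b'})=\sum_v\nu_v\log\Big|\frac{a'-b'}{a-b}\Big|_v=0\qquad(a\neq b,\ a'\neq b').
\end{equation}
It follows that $W$ is symmetric on triples of distinct points.

Now let $A\subset F$ have $n=q^{10}$ elements, where $q\geq2$ is real. Suppose that they all have height at most $H$, where $H\geq1$, and put $H_z=H+h(z)$. Let $\mu(C)=|A\cap C|/n$. Call $C$ \emph{small} if $\mu(C)\leq1/q$, \emph{giant} if $\mu(C)>1/2$, and \emph{medium} otherwise. Let $\cS$ be the family of small balls and $\cL$ its complement. Define
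$$s(z,z')=\int_{\cS}1_z1_{z'},\qquad s(z)=\E_{b\in A\setminus\{z\}}s(z,b),\qquad S=\E_{b\in A}s(b).$$
Finally, put $\bar\mu=\mu1_{\cL}$ and $\Psi_z=1_z-\bar\mu$.

\begin{lemma}\label{identity}
For every $z\in F$,
\begin{equation}\label{diag}
\int_{\cL}1_z(1-\mu)\ll qH_z\qquad\text{and}\qquad\int_{\cL}\Psi_z^2\ll qH_z.
\end{equation}
Moreover, there is a function $\phi(z)=s(z)-S/2+O(qH/n)$ such that
$$\langle\Psi_z,\Psi_{z'}\rangle=\phi(z)+\phi(z')\qquad\text{whenever }z\neq z'.$$
\end{lemma}

\begin{proof}
Let $G_z=\E_{b\in A\setminus\{z\}}1_z1_b$ and
\begin{equation}\label{G}
G=\E_{b\in A}G_b=\mu^2-\frac{\mu(1-\mu)}{n-1}.
\end{equation}
On $\cL$ we have $1_z\leq2qG_z$ and $\mu^2\leq2G$, and so $\Psi_z^2\leq1_z(1-\mu)+2(1-1_z)G$. The integrals of $G_z(1-\mu)$ and $(1-1_z)G$ are averages of values of $W$, and are $O(H_z)$ by \eqref{triple}. This proves \eqref{diag}. Next,
$$\Psi_z\Psi_{z'}=(1_z1_{z'}-G)+(G-\bar\mu1_z)+(G-\bar\mu1_{z'})-(G-\bar\mu^2).$$
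Each bracket is integrable, since it vanishes unless the ball contains at least two, but not all, points of $A\cup\{z,z'\}$. By \eqref{product}, the first bracket has integral zero, and in the second we may replace $G$ by $G_z$. The function $G_z-\mu1_z$ is zero if $z\notin A$, and is $-1_z(1-\mu)/(n-1)$ if $z\in A$. So by \eqref{diag} the second bracket has integral $s(z)+O(qH/n)$. Averaging this over $z\in A$ shows that the last has integral $S+O(qH/n)$.
\end{proof}

\begin{lemma}\label{variance}
Let $Z\subset F$ be finite and non-empty, with $H_z\leq T$ on $Z$. For any measurable $\mathcal E\subset\cS$,
$$\int_{\cL\cup\mathcal E}(\E_{z\in Z}\Psi_z)^2\leq2\Big(1-\frac1{|Z|}\Big)\E_{z\in Z}\phi(z)+O\Big(\frac{qT+w(\mathcal E)}{|Z|}\Big).$$
\end{lemma}

\begin{proof}
Expand the square, and use \eqref{diag} for the diagonal terms. Since $\Psi_z\Psi_{z'}\geq0$ on $\cS$, each other term is at most $\phi(z)+\phi(z')$.
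\end{proof}

\begin{cor}\label{count}
Let $\eta>0$ and $Q\geq q$. Suppose that $H_z\leq T$ and $\phi(z)\leq\eta^2T/4$ on a finite set $Z$. Let $f$ be a real function with $\|f\|^2\leq T$, such that the small balls where $f\neq0$ have measure at most $QT$. Then only $O(Q/\eta^2)$ points $z\in Z$ satisfy $|\langle\Psi_z,f\rangle|\geq\eta T$.
\end{cor}

\begin{proof}
Let $Z'$ consist of those points for which the inner product also has a given sign. If $Z'$ is non-empty, the Cauchy-Schwarz inequality and Lemma \ref{variance} give $\eta^2T\leq\eta^2T/2+O(QT/|Z'|)$.
\end{proof}

\section{Expansion bound}
Fix an integer $L\geq L_0$, where $L_0$ is a sufficiently large absolute constant. Implied constants in this section do not depend on $L_0$. For finite $X\subset\Qb^*$, define
$$e(X)=\min\big\{|XB|/|B|:B\subset\Qb^*,\ 1\leq|B|\leq2^L\big\}.$$
This quantity is monotone in $X$, invariant under dilation, and at least $1$ if $X$ is non-empty. For $x\geq1$, let $K(x)$ be the least $K\geq1$ such that, for every $A\subset\Qb$ with $1\leq|A|\leq x$, fewer than $|A|$ points $a\in\Qb\setminus A$ have $e(A-a)<|A|/K$. Then $K$ is non-decreasing and $K(x)\leq x$. Our aim is to bound $K(x)$ in terms of $K(x^{9/10})$.

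The first lemma is the usual region-growing argument; see for instance \cite{LR}.

\begin{lemma}\label{cluster}
Let $B$ be a pseudometric space with at most $2^L$ points, and let $r>0$. There are subsets $B_i$ of diameter $O(Lr)$, at mutual distances greater than $r$, which together cover at least half of $B$.
\end{lemma}

\begin{proof}
Pick a point, and take the least integer $k\geq0$ for which its closed $(k+1)r$-neighbourhood is at most twice as large as its closed $kr$-neighbourhood. Then $k\leq L$. Take the smaller neighbourhood as one of the $B_i$, delete the larger from $B$, and repeat.
\end{proof}

The second allows us to combine sets of very different heights.

\begin{lemma}\label{scales}
Let $r_i>0$ satisfy $r_{i+1}\geq40r_i$, and let $X_i\subset X$ consist of elements with heights in $[r_i,4r_i]$. Then $\sum_ie(X_i)\ll Le(X)$.
\end{lemma}

\begin{proof}
Let $B$ attain $e(X)$, and write $B(p,r)=\{y\in B:h(y/p)\leq r\}$. Fix $i$ and put $r=r_i$. Call $B(p,r/4)$ the \emph{core} of $p\in XB$, and call $p$ \emph{heavy} if its core contains more than half of $B(p,10r)$. Two heavy points within distance $9r$ have intersecting cores, since otherwise each core would be larger than the other. They are therefore within distance $r/2$.

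Take a maximal set $P$ of heavy points at mutual distances greater than $9r$. Say that $y\in B$ is \emph{lost} if $xy$ is heavy for some $x\in X_i$. A lost point has distance between $r/2$ and $9r/2$ from some $p\in P$. It therefore lies in $B(p,10r)$, and in none of the cores of points of $P$. These cores are disjoint, and by heaviness their total size is at least the number of lost points. So the set $B_i$ of points which are not lost has $|B_i|\geq|B|/2$.

If $p\in X_iB_i$, then $B(p,10r_i)$ is non-empty and at least twice as large as $B(p,r_i/4)$. For a given $p$, this can happen for at most $L+1$ indices. Hence $(L+1)|XB|\geq\sum_i|X_iB_i|\geq\frac12|B|\sum_ie(X_i)$.
\end{proof}

We come to the main lemma.

\begin{lemma}\label{mainlemma}
Let $H\geq1$, and let $A\subset\Qb$ consist of $n$ numbers of height at most $H$, where $1\leq n\leq2^L$. Let $D\subset\Qb\setminus A$ be finite, with $|D|\geq n/10$, and suppose that
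\begin{equation}\label{spread}
1+\E_{b,c\in A}\,h\Big(\frac{c-a}{b-a}\Big)\geq\frac H{400}\qquad\text{for all }a\in D.
\end{equation}
Then some $a\in D$ satisfies $e(A-a)\geq n/(L^{1000}K(n^{9/10}))$.
\end{lemma}

The plan is as follows. If small balls carry much of the overlap, we apply the definition of $K$ inside them. Otherwise, the representations of each product fall into a few classes, within which the factors have almost the same absolute values. This rules out small $H$. For large $H$, it allows us to apply the definition of $K$ inside intersections of many medium balls.

\begin{proof}
Put $q=n^{1/10}$, $K=K(n/q)$ and $\Lambda=\min(K,q)$. Suppose that the conclusion fails. Since $e(A-a)\geq1$, we have $q>L^{100}$.

For $a\in D$, the elements of $A-a$ have height at most $2H_a$. Apply Lemma \ref{cluster}, with $r=4H_a$, to a set attaining $e(A-a)$. The sets $(A-a)B_i$ are disjoint. Choosing the best $B_i$ and dividing it by one of its elements, we obtain a set $B_a$ with $1\leq|B_a|\leq2^L$ and
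\begin{equation}\label{Ba}
|(A-a)B_a|\leq\frac{2n|B_a|}{L^{1000}K},\qquad h(y)\ll LH_a\quad(y\in B_a).
\end{equation}
Let $F$ contain $A$, $D$ and all the $B_a$, and adopt the notation of Section \ref{overlap}.

For $A'\subset A$ with $1\leq|A'|\leq n/q$, call $a\in D$ \emph{exceptional for $A'$} if $e(A'-a)<|A'|/(LK)$. The definition of $K$, applied to a subset of $A'$ of size $\lceil|A'|/L\rceil$, shows that
\begin{equation}\label{exc}
\text{at most $(|A'|-1)/L$ points are exceptional for $A'$.}
\end{equation}

\medskip\noindent\textit{Step 1: small balls carry little overlap.}
Let $\beta(a)$ be the part of $s(a)=\int_{\cS}1_a\mu$ coming from balls $C$ such that $a$ is exceptional for $A\cap C$. By \eqref{exc},
\begin{equation}\label{beta}
\sum_{a\in D}\beta(a)\leq\frac1L\int_{\cS}\mu(n\mu-1)\leq\frac{nS}L.
\end{equation}
Fix $a\in D$. For $y_0\in B_a$, let $B_{v,y_0}=\{y\in B_a:|y|_v\leq|y_0|_v\}$. Its average size over $y_0$ is at least $|B_a|/2$. Therefore
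$$I:=\E_{y_0}\int_{\cS}1_a(C)\,\big|((A\cap C)-a)B_{v(C),y_0}\big|\,dw\geq\frac{n|B_a|}{2LK}(s(a)-\beta(a)).$$
Given $y_0$, a product $p\in(A-a)B_a$ is counted only by balls with $t(C)\geq\log|p/y_0|_v-\iota_v$. A small ball omits at least half of $A$, so by \eqref{basic} the balls counting $p$ have measure at most
$$2\E_{c\in A}\big(h((c-a)y_0/p)+2\big)\ll LH_a.$$
Thus $I\ll LH_a|(A-a)B_a|$, and \eqref{Ba} gives $s(a)\leq\beta(a)+L^{-70}H_a$.

Let $H'$ be a median of $H_a$ on $D$, and let $Z=\{a\in D:H_a\leq H'\}$. Since $|Z|\geq n/20$, Lemma \ref{variance} with $\mathcal E=\emptyset$ gives $\E_Z\phi\geq-O(qH'/n)$. By Lemma \ref{identity} and \eqref{beta},
$$S/2\leq\E_{a\in Z}s(a)+O(qH'/n)\leq20S/L+O(L^{-70}H').$$
Hence $S\ll L^{-70}H'$. Define
$$D_1=\{a\in D:H_a\geq H',\ \beta(a)\leq S\},\qquad A_1=\{b\in A:s(b)\leq LS\}.$$
Then $|D_1|\gg n$ and $|A_1|\geq(1-1/L)n$, and
\begin{equation}\label{regular}
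S+s(z)+|\phi(z)|\ll L^{-69}H_a\qquad(a\in D_1,\ z\in A_1\cup\{a\}).
\end{equation}
In particular, Corollary \ref{count} applies to $A_1$, with $T$ a constant multiple of $H_a$, whenever $\eta\gg L^{-32}$.

\medskip\noindent\textit{Step 2: classifying the representations.}
Fix $a\in D_1$, and write $B=B_a$ and $\xi_v(b)=\log|b-a|_v$. Let $\rho_v$ be the $\lceil n/q^3\rceil$-th smallest of the numbers $\xi_v(b)$, $b\in A$. Call $b$ \emph{deep at $v$} if $\xi_v(b)<\rho_v$. Fewer than $n/q^3$ points are deep at any one place. Let $\nu_v\ell_v$ be the measure of the medium balls at $v$ which contain $a$. By \eqref{diag}, $\sum_v\nu_v\ell_v\ll qH_a$. Define
\begin{align*}
\delta(b,c)&=\sum_v\nu_v\big|\max(\xi_v(b),\rho_v)-\max(\xi_v(c),\rho_v)\big|,\\
h^*(y)&=\sum_v\nu_v\min\big(\big|\log|y|_v\big|,\ell_v\big).
\end{align*}
Both $\delta(b,c)$ and $h^*(y/y')$ are pseudometrics. We claim that $A_1\times B$ has a partition into at most $n|B|/(L^{10}\Lambda)$ classes, such that any $(b,y)$ and $(c,y')$ in one class satisfy
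\begin{equation}\label{class}
(b-a)y=(c-a)y',\qquad\delta(b,c)\leq2L^{-4}H_a,\qquad h^*(y/y')\leq4L^{-4}H_a.
\end{equation}

Let $\mathcal F$ be the family of balls $C\ni a$ with $t(C)\geq\rho_{v(C)}$. We have $(\xi_v(c)-\rho_v)^+\leq q^3\E_{b\in A}(\xi_v(c)-\xi_v(b))^+$, so averaging \eqref{basic} over $c\in A$ gives $w(\mathcal F\cap\cS)\ll q^3H_a$. Put $\theta(u,t)=u/(|u|+|t|)$, and note that
$$\int_{\mathbb R}\theta(u,t)^2\,dt=2|u|,\qquad\frac{\partial\theta}{\partial u}=\frac{|t|}{(|u|+|t|)^2}.$$
For $b\in A_1$ and $y\in B$, define
$$\Phi_b=\Psi_b1_{\mathcal F},\qquad\Theta_y(C)=\theta(\log|y|_{v(C)},t(C))1_{\mathcal F}(C).$$
Then $\|\Theta_y\|^2\leq4h(y)\ll LH_a$. Also $\|\Phi_b\|^2\ll H_a$, by \eqref{triple} and the inequality $\Psi_b^2\leq2(1-\mu)1_b+\mu(1-1_b)$.

Suppose that $(b-a)y=(c-a)y'$, and consider the contribution of a place $v$ to $\langle\Phi_b-\Phi_c,\Theta_y-\Theta_{y'}\rangle$. Write $u=\log|y|_v$ and $u'=\log|y'|_v$. By symmetry, assume that $\xi_v(b)\leq\xi_v(c)$. The contribution is then
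$$\nu_v\int_{\rho_v}^\infty\PP\big(\xi_v(b)+\zeta_v\leq t<\xi_v(c)+\zeta_v\big)\big(\theta(u,t)-\theta(u',t)\big)\,dt.$$
Let $\nu_v\Delta_v$ be the term of $\delta(b,c)$ at $v$. Since $u-u'=\xi_v(c)-\xi_v(b)\geq\Delta_v$, the integrand is non-negative. When $0\leq\zeta_v\leq\iota_v$, the admissible $t$ include an interval of length $\Delta_v$, on which
$$\theta(u,t)-\theta(u',t)\geq\frac{\Delta_v|t|}{U_v^2},\qquad U_v:=|\xi_v(b)|+|\xi_v(c)|+|u|+|u'|+\iota_v.$$
So the contribution is $\gg\nu_v\Delta_v^3/U_v^2$ if $\Delta_v>0$. As $\sum_v\nu_vU_v\ll LH_a$, H\"older's inequality gives
\begin{equation}\label{bias}
\langle\Phi_b-\Phi_c,\Theta_y-\Theta_{y'}\rangle\gg\frac{\delta(b,c)^3}{(LH_a)^2}.
\end{equation}

Let $R(y)=\{b\in A_1:|\langle\Phi_b,\Theta_y\rangle|\geq L^{-15}H_a\}$. Say that $b,c\in A_1$ are \emph{linked} if $b=c$ or $|\langle\Phi_b,\Phi_c\rangle|\geq L^{-32}H_a$. Corollary \ref{count}, applied to $f=L^{-1/2}\Theta_y$ and $f=\Phi_c$, shows that $|R(y)|\ll L^{31}q^3$ and that each point is linked to $O(L^{64}q^3)$ points. Discard a pair $(b,y)$ if $b$ is linked to a point of $R(y)$, or if
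$$\sum_{v:\ b\text{ is deep at }v}\nu_v\ell_v>L^{-4}H_a.$$
This sum has mean $O(H_a/q^2)$ over $b\in A$. So the number of discarded pairs is $\ll(L^{95}q^6+L^4n/q^2)|B|\ll L^4n|B|/q^2$. Make each of them a class by itself.

Among the remaining pairs with a given product, choose a maximal family $(b_i,y_i)$, $1\leq i\leq J$, with $\delta(b_i,b_{i'})>L^{-4}H_a$ for $i\neq i'$. We have $b_i\notin R(y_i)$, so \eqref{bias} forces $b_i\in R(y_{i'})$ or $b_{i'}\in R(y_i)$ whenever $i\neq i'$. It follows that no two of the $b_i$ are linked, and that some $R(y_i)$ contains $J'\geq(J-1)/2$ of them. Apply the Cauchy-Schwarz inequality to $\Theta_{y_i}$ and a suitably signed sum of the corresponding $J'$ functions $\Phi_b$. This gives
$$(J'L^{-15}H_a)^2\ll LH_a\big(J'H_a+J'^2L^{-32}H_a\big),$$
and hence $J\ll L^{31}$.

Assign each remaining pair $(b,y)$ with this product to a class $i$ for which $\delta(b,b_i)\leq L^{-4}H_a$. The first two conditions in \eqref{class} hold. So does the third, because $|u-u'|=\Delta_v$ at every place where neither $b$ nor $c$ is deep. There are $O(L^{31}|(A-a)B|+L^4n|B|/q^2)$ classes in total, and the claim follows from \eqref{Ba}.

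\medskip\noindent\textit{Step 3: ratios of small height.}
With $a\in D_1$ still fixed, choose $(b,y)$ uniformly from $A_1\times B$, and then $(c,y')$ uniformly from its class. Both $b$ and $c$ are uniform on $A_1$. Given the class, they are independent and identically distributed. Put $\lambda=(c-a)/(b-a)$. For any fixed $\lambda_0$,
\begin{equation}\label{atoms}
\PP(\lambda=\lambda_0)\leq\frac{\text{number of classes}}{|A_1||B|}\leq2L^{-10}.
\end{equation}
A ball containing $a$ at a level below $\rho_v-\iota_v$ is small. By \eqref{pair}, therefore,
$$\sum_v\nu_v(\rho_v-\xi_v(b))^+\leq s(a,b)+2\sum_{v:\ b\text{ is deep at }v}\nu_v\iota_v.$$
The right side has mean at most $s(a)+2q^{-3}$ over $A$. Since $2h(\lambda)=\sum_v\nu_v|\xi_v(b)-\xi_v(c)|$, it follows from \eqref{regular} and \eqref{class} that $\E h(\lambda)\ll L^{-4}H_a$. In particular, some outcome has $\lambda\neq1$ and $h(\lambda)\ll L^{-4}H_a$. The identity
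\begin{equation}\label{recover}
a=b-\frac{c-b}{\lambda-1}
\end{equation}
then gives $H_a\ll H+L^{-4}H_a$. We conclude that
\begin{equation}\label{low}
H_a\ll H\qquad\text{and}\qquad\E h(\lambda)\ll L^{-4}H.
\end{equation}

Let $g(a)$ be the measure of the giant balls which omit $a$. Every giant ball $C$ has $\PP(b,c\in C,\ b\neq c)\geq\PP(b\in C)^2-\PP(\lambda=1)\geq1/5$. By \eqref{triple} and the symmetry of $W$,
\begin{equation}\label{giant}
g(a)\leq5(\E h(\lambda)+2)\ll L^{-4}H+1.
\end{equation}

\medskip\noindent\textit{Step 4: the case $H<L^2$.}
In this step, $o(1)$ tends to zero as $L\to\infty$, uniformly in the sets involved. At an infinite place $v$, write $\omega_v(x)=x/|x|$ in the chosen embedding. By \eqref{low}, $\E h(\lambda)=o(1)$. Together with \eqref{atoms} and Theorem \ref{bilu}, this gives, for each fixed $k\geq1$,
$$\sum_{v\mid\infty}\nu_v\big|\E_{b\in A_1}\omega_v(b-a)^k\big|^2\leq\E\sum_{v\mid\infty}\nu_v\operatorname{Re}\big(\omega_v(\lambda)^k\big)=o(1).$$
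The inequality is Cauchy-Schwarz, applied after conditioning on the class. By the Erd\H{o}s-Tur\'an inequality, the directions $\omega_v(b-a)$, $b\in A$, have discrepancy $o(1)$ on average over $v$. This holds for every $a\in D_1$. So there are infinite places of total weight at least $1/2$, at each of which the discrepancy is $o(1)$ for all $a$ in a set $D_v\subset D_1$ with $|D_v|\geq|D_1|/2$.

Fix such a place. Apply a similarity of $\mathbb C$, which preserves the measure on discs, so that $0$ and $1$ are a farthest pair of points of $D_v$. The function
$$\operatorname{Re}\Big(\frac z{|z|}-\frac{z-1}{|z-1|}\Big)$$
is non-negative and has mean $o(1)$ on $A$. For fixed $\eta>0$, it is bounded away from zero on the set where $0<|z|\leq4$ and $|\operatorname{Im}z|\geq\eta|z|$. The sectors $|\operatorname{Im}z|<\eta|z|$ contain a proportion $O(\eta)+o(1)$ of $A$. Hence the disc $|z|\leq4$ contains a proportion $o(1)$ of $A$.

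Every disc with centre in the unit disc and radius in $[2,3]$ contains $D_v$ and lies in $|z|\leq4$. On these discs, $\E_{a\in D_1}\Psi_a\geq1/3$. Over all the chosen places, they have total measure $\approx1$. Lemma \ref{variance}, with $Z=D_1$, now gives $1\ll L^{-69}H+qH/n$, a contradiction.

\medskip\noindent\textit{Step 5: the case $H\geq L^2$.}
Now $g(a)\ll H/L^2$ on $D_1$, by \eqref{giant}. Put $\gamma=\bar\mu-1_{\{\mu>1/2\}}$ and $\Gamma=\|\gamma\|^2$. With $G$ as in \eqref{G}, we have $\gamma^2\leq4G(1-\mu)$, so $\Gamma\ll H$ by \eqref{triple}. In the other direction, for $a\in D_1$, \eqref{spread} and \eqref{triple} give
$$\frac H{400}-1\leq\int G(1-1_a)\leq S+\Gamma+g(a).$$
Thus $\Gamma\approx H$.

By Corollary \ref{count}, we can remove $O(L^4q)$ points from $A_1$ and $D_1$, leaving sets $A_2$ and $D_2$ on which $|\langle\Psi_z,\gamma\rangle|\leq H/L^2$. For distinct $z,z'\in A_2\cup D_2$, Lemma \ref{identity} and \eqref{regular} give
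$$\langle\Psi_z+\gamma,\Psi_{z'}+\gamma\rangle=(1+O(L^{-2}))\Gamma.$$
Let $m(z,z')$ be the measure of the medium balls containing $z$ and $z'$. The left side above is the sum of $s(z,z')$, $m(z,z')$ and the measure of the giant balls omitting both points. Hence
\begin{equation}\label{mupper}
m(z,z')\leq(1+O(L^{-2}))\Gamma.
\end{equation}
Since $s(a)+g(a)\ll H/L^2$, it also follows that, for each $a\in D_2$,
\begin{equation}\label{mlower}
m(a,b)\geq(1-O(L^{-2}))\Gamma\quad\text{for at least half of the }b\in A_2.
\end{equation}

Put $j=3L$. Consider tuples $\bC=(C_1,\dots,C_j)$ of medium balls, with the product measure, and let $A_{\bC}$ be the set of points of $A_2$ lying in every $C_i$. Call $\bC$ \emph{thin} if $1\leq|A_{\bC}|\leq Lq$. By \eqref{mupper},
$$\int|A_{\bC}|(|A_{\bC}|-1)=\sum_{b\neq c\in A_2}m(b,c)^j\ll n^2\Gamma^j.$$
By \eqref{exc}, we can therefore fix $a\in D_2$ such that
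\begin{equation}\label{fewexc}
\int_{\bC\text{ thin, }a\text{ exceptional for }A_{\bC}}|A_{\bC}|\ll\frac{n\Gamma^j}L.
\end{equation}
From now on, all balls are medium and contain this $a$.

Apply Lemma \ref{cluster} to $B_a$, with the pseudometric $h^*(y/y')$ and $r=4L^{-4}H_a$. No class from Step 2 meets two of the sets $A_1\times B_i$, so $\sum_i|(A_1-a)B_i|$ is at most the number of classes. A dilate $B'$ of one of the $B_i$ therefore satisfies
\begin{equation}\label{Bprime}
|(A_2-a)B'|\leq\frac{2n|B'|}{L^{10}\Lambda},\qquad h^*(y)\ll L^{-3}H\quad(y\in B').
\end{equation}

Let $\nu_v\tau_v(t)$ be the measure of the balls at $v$ with level at least $t$. The function $\tau_v$ is non-increasing and $1$-Lipschitz, with values in $[0,\ell_v]$. Write $\tau(C)=\tau_{v(C)}(t(C))$. For $x\geq0$, the balls at $v$ with $\tau(C)\leq x$ have measure $\nu_v\min(x,\ell_v)$. Say that $C$ \emph{accepts} $y\in B'$ if $\log|y|_{v(C)}\leq\tau(C)/j$. The balls which do not accept a given $y$ have measure at most $jh^*(y)\ll H/L^2$. Let $B_{\bC}$ be the set of $y\in B'$ accepted by every $C_i$. We estimate
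$$I'=\int|(A_{\bC}-a)B_{\bC}|$$
in two ways.

For an upper bound, fix $p=(b_0-a)y_0$, with $b_0\in A_2$ and $y_0\in B'$. Suppose that a ball $C$ at $v$ contains $b$ and accepts $y$, for some representation $p=(b-a)y$. Then $\log|p|_v\leq t(C)+\iota_v+\tau(C)/j$, and so
$$(1-1/j)\tau(C)\leq\tau_v(\log|p|_v)+\iota_v.$$
Moreover, by the properties of $\tau_v$, and \eqref{basic} with $u_v=\xi_v(b_0)$,
$$\sum_v\nu_v\tau_v(\log|p|_v)\leq h^*(y_0)+\sum_v\nu_v\tau_v(\xi_v(b_0))\leq h^*(y_0)+m(a,b_0)+1.$$
By \eqref{mupper}, all such balls together have measure at most $(1+O(1/L))\Gamma$. The tuples which count $p$ thus have measure $O(\Gamma^j)$, and \eqref{Bprime} gives
\begin{equation}\label{upper}
I'\ll\frac{n|B'|\Gamma^j}{L^{10}\Lambda}.
\end{equation}

For a lower bound, take $b$ as in \eqref{mlower} and any $y\in B'$. The tuples with $b\in A_{\bC}$ and $y\in B_{\bC}$ have measure at least $(1-O(L^{-2}))^j\Gamma^j\geq\Gamma^j/2$. We check that most of them are thin. Let $f$ be the indicator function of the medium balls containing $a$ and $b$, so that $\|f\|^2=m(a,b)\approx H$. By Corollary \ref{count}, all but $O(q)$ points $c\in A_2$ satisfy
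$$\int f1_c=\langle\Psi_c,f\rangle+\int f\mu\leq\frac34m(a,b).$$
Since $n(3/4)^j\leq1$, it follows that
$$\int_{\bC:\ b\in A_{\bC}}|A_{\bC}|=\sum_{c\in A_2}\Big(\int f1_c\Big)^j\ll q\Gamma^j.$$
So the tuples which contain $b$ and are not thin have measure $O(\Gamma^j/L)$. Summing over $b$ and $y$ gives
$$\int_{\bC\text{ thin}}|A_{\bC}||B_{\bC}|\gg n|B'|\Gamma^j.$$
By \eqref{fewexc}, this remains true if we omit the tuples such that $a$ is exceptional for $A_{\bC}$. Each remaining tuple has both $e(A_{\bC}-a)\geq|A_{\bC}|/(LK)$ and $e(A_{\bC}-a)\geq1\geq|A_{\bC}|/(Lq)$. Hence $I'\gg n|B'|\Gamma^j/(L\Lambda)$, which contradicts \eqref{upper}.
\end{proof}

\section{Proof of Theorem \ref{main}}
In this section we prove the theorem with $\Qb$ in place of $\mathbb C$. Section \ref{complex} removes this restriction. We first claim that
\begin{equation}\label{rec}
K(x)\leq L^{1002}K(x^{9/10})\qquad(1\leq x\leq2^L).
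\end{equation}
Write $K=K(x^{9/10})$, and let $A,D\subset\Qb$ be disjoint sets of size $n\leq x$. It is enough to find $a\in D$ with $e(A-a)\gg n/(L^{1001}K)$. We may assume that $n\geq L$.

For distinct $z,z'\in A\cup D$, consider the $\lceil n/2\rceil$-th smallest of the numbers $1+h((c-z)/(z'-z))$, $c\in A$. Let $H_0$ be its minimum over $z$ and $z'$. After applying an affine map to $A$ and $D$, we may assume that the minimum is attained at $z=0$, $z'=1$. Put
$$A^-=\{b\in A:h(b)\leq H_0\},\qquad A^+=\{b\in A:h(b)>100H_0\},$$
and $D'=\{a\in D:h(a)\leq10H_0\}$. Then $|A^-|\geq n/2$. Write $\lambda_a=(c-a)/(b-a)$. There are three cases.

Suppose first that $|A^+|\leq n/4$. By the choice of $H_0$, for any $a\in D$ and $b\in A$, at least $n/4$ points $c\in A\setminus A^+$ have $1+h(\lambda_a)\geq H_0$. So Lemma \ref{mainlemma} applies to $A\setminus A^+$ and $D$, with $H=100H_0$.

Suppose next that $|D'|\leq n/2$. For $a\in D\setminus D'$ and distinct $b,c\in A^-$, the identity \eqref{recover} gives $h(\lambda_a)\geq h(a)-6H_0\geq4H_0$. So Lemma \ref{mainlemma} applies to $A^-$ and $D\setminus D'$, with $H=H_0$.

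Finally, suppose that $|A^+|>n/4$ and $|D'|>n/2$. Split $A^+$ into the sets $A_i=\{b\in A^+:2^i\leq h(b)<2^{i+1}\}$. For distinct $a,a'\in D'$ and distinct $b,c\in A_i$,
$$\frac{\lambda_a-1}{\lambda_{a'}-1}-1=\frac{a-a'}{b-a},$$
and so $h(\lambda_a)+h(\lambda_{a'})\geq h(b)-35H_0\geq2^{i-1}$. If $|A_i|\geq2$, it follows that all but at most one $a\in D'$ satisfy \eqref{spread} for $A_i$, with $H=2^{i+1}$. By Lemma \ref{mainlemma}, all but at most $1+n/10$ points $a\in D'$ have
$$e(A_i-a)\geq\frac{|A_i|}{L^{1000}K}.$$
This also holds trivially if $|A_i|\leq1$. By averaging, some $a\in D'$ has $\sum_ie(A_i-a)\gg n/(L^{1000}K)$. The elements of $A_i-a$ have heights in $[r_i,4r_i]$, where $r_i=\frac89\cdot2^i$. Applying Lemma \ref{scales} to each residue class of $i$ modulo $6$ completes the proof of \eqref{rec}.

Iterating \eqref{rec}, and using $K(3)\leq3$, we obtain
\begin{equation}\label{Kbound}
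K(n)\leq L^{O(\log\log n)}\qquad(3\leq n\leq2^L).
\end{equation}

It remains to treat all sizes of $B$ at once, and to allow $a\in A$. Let $|A|=n\geq3$. For each $i\geq1$, put $L_i=2^iL_0\lceil\log_2n\rceil$, and choose two disjoint subsets of $A$ of size $\lceil n/2^{i+2}\rceil$. For each of these subsets $A'$, place in $E$ all $a\notin A'$ with $e(A'-a)<|A'|/K(n)$, where $e$ and $K$ are defined using $L=L_i$. Then
$$|E|<2\sum_{i\geq1}\frac n{2^{i+2}}=\frac n2.$$
Given $a\notin E$ and $B$, take the least $i\geq1$ with $|B|\leq2^{L_i}$. One of the two subsets omits $a$, so
$$|(A-a)B|\geq\frac{n|B|}{2^{i+2}K(n)}.$$
Since $2^{i+2}\leq L_i\ll\log(n|B|)$, the result follows from \eqref{Kbound}. \qed

\begin{proof}[Proof of Corollary \ref{maincor}]
Choose $a\in D$ with $-a\notin E$. For the first bound, apply Theorem \ref{main} to $B=(A+a')\setminus\{0\}$. For the second, apply it to $B=(A+a)^{(k-1)}\setminus\{0\}$, which has at most $|A|^{k-1}$ elements, and use induction on $k$. The last assertions follow on taking $D=\pm A$ and $a'=0$.
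\end{proof}

\subsection{Remarks}
If $3\leq|D|\leq|A|$, we can apply Theorem \ref{main} to a subset of $A$ of size $|D|$. This gives
$$\max_{a\in D}|(A+a)(A+a)|\geq|D||A|^{1-o(1)},$$
and in particular proves \cite[Conjecture 1]{FHZ} for every ratio $|D|/|A|\approx1$.

The set $E$ cannot be made much smaller. For each $0<\alpha<1$, Fang, He and Zhu \cite[Theorem 1]{FHZ} construct arbitrarily large real sets $A$ with $\gg|A|^\alpha$ shifts $a$ satisfying $|(A+a)(A+a)|\leq|A|^{2-c(1-\alpha)}$, where $c>0$ is absolute.

Some power of a logarithm must be lost in Theorem \ref{main}, as the multiplication table $A=B=\{1,\dots,n\}$ shows \cite{Ford}. It is natural to expect that the exponent $\kappa\log\log|A|$ can be replaced by a constant. We have not been able to prove this.

\section{The complex setting}\label{complex}
Suppose that Theorem \ref{main} fails for some $A\subset\mathbb C$, with the constant $\kappa$ obtained above. Then there is a set $D\subset\mathbb C$ of size $\lceil|A|/2\rceil$, and for each $a\in D$ a set $B_a$ which violates the bound.

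Let $V$ be the union of $\{0\}$, $A$, $D$ and all the $B_a$. Let $R$ be the $\mathbb Q$-algebra generated by $V$ and the inverses of the non-zero elements of $V-V$. Since $R$ is finitely generated, the Nullstellensatz provides a homomorphism $\sigma:R\to\Qb$. It is injective on $V$, because non-zero differences are units of $R$. It therefore preserves the sizes of $A$, $D$ and each $B_a$, and $0\notin\sigma(B_a)$. Furthermore,
$$|(\sigma(A)-\sigma(a))\sigma(B_a)|=|\sigma((A-a)B_a)|\leq|(A-a)B_a|.$$
Thus the bound fails for $\sigma(A)$ at every point of $\sigma(D)$, contradicting the algebraic case. This completes the proof of Theorem \ref{main}.

\end{document}
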